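# The Haagerup property implies K-amenability for discrete quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we prove that every discrete quantum group with the Haagerup property is K-amenable. This is the quantum counterpart of a theorem of Higson–Kasparov and Tu. No unimodularity, torsion-freeness or exactness is assumed. In particular, the full and reduced crossed products by such a quantum group are KK-equivalent. We also prove that the Drinfeld double of a discrete quantum group is K-amenable as soon as the double has the Haagerup property. The proof is direct, and rests on an additivity formula for commutators in tensor products of spectral triples. We apply these results to monoidally equivalent compact quantum groups and to their colinking quantum groupoids.

**Keywords.** Discrete quantum groups, Drinfeld double, Haagerup property, K-amenability, monoidal equivalence, equivariant Kasparov theory.

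**Contents.** Introduction. 1. Preliminary notations. 2. Discrete quantum groups and their doubles. 3. Equivariant Kasparov theory. 4. Tensor products of spectral triples. 5. Approximate embeddings in the regular representation. 6. Haagerup property and K-amenability. 7. Monoidal equivalence and K-amenability. 8. Appendix.

## Introduction

K-amenability was defined by Cuntz [7] for discrete groups and by Julg and Valette [17] for locally compact groups. It requires that the unit of the Kasparov ring of the group be carried by a representation weakly contained in the regular one. Full and reduced crossed products are then KK-equivalent. The main general criterion is due to Higson and Kasparov (9.4 [16]) and Tu [21]: groups with the Haagerup property are K-amenable. It is obtained together with the Baum–Connes conjecture, from a proper affine action on a Hilbert space.

Building on the equivariant Kasparov theory of Baaj and Skandalis [3], Vergnioux [22] extended K-amenability to quantum groups. He proved it for amalgamated free products of amenable discrete quantum groups. Fima [13] and Fima and Freslon [14] then treated HNN extensions and graphs of amenable discrete quantum groups. These proofs use Bass–Serre trees.

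Another source of examples is the monoidal equivalence of Bichon, De Rijdt and Vaes [4]. Voigt [24] showed that it preserves equivariant Kasparov categories. Combined with an analysis of $SU_q(2)$, this gives the K-amenability of free quantum groups and of the duals of quantum automorphism groups [24, 23, 25]. Baaj and Crespo [2] extended the invariance theorem to regular locally compact quantum groups, and Crespo [6] derived it from a Kasparov theory for measured quantum groupoids on a finite basis. Such results transport Kasparov cycles, but a cycle must first be constructed for one of the quantum groups.

The Haagerup property for quantum groups was developed by Daws, Fima, Skalski and White [9]. Brannan [5] and De Commer, Freslon and Yamashita [12] established it for free quantum groups, the latter again by means of monoidal equivalence. Thus the two properties were proved separately for the same examples. To our knowledge, it was not known whether the Haagerup property implies K-amenability, even for unimodular discrete quantum groups.

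In this article, we settle this question. Let $\Gamma$ be a countable discrete quantum group. We prove the following statements.

- If $\Gamma$ has the Haagerup property, then $\Gamma$ is K-amenable (6.2.1).
- If the Drinfeld double of $\Gamma$ has the Haagerup property, then the double is K-amenable (6.2.1). In that case, every discrete quantum group monoidally equivalent to $\Gamma$ is K-amenable as well (7.2.2).

The strategy is inspired by [16]. A tensor power replaces the Fock space of the affine Hilbert space, and the number of factors replaces the dilation of the cocycle. Two new arguments make up for the lack of geometry. First, the commutators of a product of $n$ spectral triples grow only like $\sqrt n$, because a quantum trace of their squares is exactly additive (4.1.2). Second, a subspace on which almost all coefficients of a representation are small embeds approximately in the regular representation, with constants independent of the representation (5.2.1). This takes the place of a proper algebra. For discrete groups, we obtain a proof of the classical theorem which does not use E-theory.

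We make no claim about the Baum–Connes conjecture, and the case of general locally compact quantum groups remains open.

The chapters have the following content.

- *Chapters 1 and 2.* We fix notations and recall the facts we need about discrete quantum groups and Drinfeld doubles.
- *Chapter 3.* We give a criterion for K-amenability in terms of paths of projections.
- *Chapter 4.* We prove the additivity formula and attach a path of spectral triples to an almost invariant vector.
- *Chapter 5.* We construct the approximate embeddings.
- *Chapter 6.* We prove the main theorem.
- *Chapter 7.* We turn to ergodic actions and colinking quantum groupoids.
- *Chapter 8.* The appendix contains a lemma on quasicentral approximate units.

## 1. Preliminary notations

- Hilbert spaces are complex and separable, with inner products linear in the second variable. For a unit vector $\xi$, we write $\theta_\xi$ for the projection onto $\mathbb C\xi$. The symbol $\odot$ stands for algebraic tensor products, and $\otimes$ for Hilbertian or minimal ones.
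- A grading on a Hilbert space is a self-adjoint unitary $\gamma$. An operator is even (resp. odd) if it commutes (resp. anticommutes) with $\gamma$.
- Let $D$ be self-adjoint and $a$ bounded. We say that $[D,a]$ is *bounded* if $a$ preserves the domain of $D$ and the commutator extends to a bounded operator. It suffices that $a$ map a core into the domain, with a bounded commutator on that core. Such operators $a$ form a $*$-algebra, on which $[D,\cdot\,]$ is a derivation. We have
$$[D,a^*]=-[D,a]^*,\qquad \|[(D\pm i)^{-1},a]\|\leqslant\|[D,a]\|.\tag{1.1}$$
- If $D$ is a self-adjoint operator in a closed subspace of $\mathscr H$ and $f\in C_0(\mathbb R)$, we extend $f(D)$ to $\mathscr H$ by zero.

## 2. Discrete quantum groups and their doubles

### 2.1. Discrete quantum groups

We fix a second countable compact quantum group $\mathbb G$ with discrete dual $\Gamma$. We refer to [18] for the facts below.

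**2.1.1. Notations.** — Let $\mathcal O$ be the Hopf $*$-algebra of coefficients of $\mathbb G$, with coproduct $\Delta$, counit $\varepsilon$ and Haar state $h$. Let $(L^2(\mathbb G),\lambda,\Lambda)$ be the G.N.S. construction of $h$. We denote by $S$ the closure of $\lambda(\mathcal O)$ and by $S_u$ the enveloping C\*-algebra of $\mathcal O$. Norms of elements of $\mathcal O$ are taken in $S_u$.

- Let $I$ be the countable set of classes of irreducible representations of $\mathbb G$. For $\alpha\in I$, we can choose a unitary representative $u^\alpha=(u_{ij})$ of size $d_\alpha$ and numbers $q_i=q_i^\alpha>0$ such that
$$\Delta(u_{il})=\sum_j u_{ij}\otimes u_{jl},\qquad \sum_l u_{jl}u_{kl}^*=\delta_{jk},\qquad \sum_i q_i\,u_{ij}u_{ik}^*=q_j\delta_{jk}.\tag{2.1}$$
The last relation expresses that $(u_{ij}^*)$ is equivalent to a unitary representation.
- The $u^\alpha_{ij}$ form a basis of $\mathcal O$. The spaces $\mathcal O_\alpha=\operatorname{span}\{u^\alpha_{ij}\}$ are mutually orthogonal for the inner product $h(a^*b)$, and $\mathcal O_\alpha^*=\mathcal O_{\bar\alpha}$.
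- A finite set $J\subset I$ is *symmetric* if it contains the trivial class and is stable under conjugation. We then denote by $E_J$ the orthogonal projection of $\mathcal O$ onto $\mathcal O_J=\bigoplus_{\alpha\in J}\mathcal O_\alpha$. It commutes with the involution.
- Every $z\in\mathcal O$ is analytic for the modular group of $h$. Hence $R(z):\Lambda(a)\mapsto\Lambda(az)$ extends to a bounded operator, which commutes with $S$.

**2.1.2. Definition.** — A *representation* of $\Gamma$ is a unital $*$-representation $(\mathscr H,\pi)$ of $\mathcal O$. The trivial representation is $\varepsilon$ and the regular one is $\lambda$. The tensor product of $\pi_1$ and $\pi_2$ is $(\pi_1\otimes\pi_2)\Delta$.

### 2.2. Drinfeld doubles

Let $\mathbb D$ be the Drinfeld double of $\mathbb G$. It is a locally compact quantum group with $C_0(\mathbb D)=c_0(\Gamma)\otimes S$. Let $\widehat{\mathcal O}=\bigoplus_\alpha M_{d_\alpha}(\mathbb C)$ (algebraic direct sum) be the convolution algebra of $\mathbb G$. For a state $\mu$ of $S_u$, put $\mu(u^\alpha)=(\mu(u^\alpha_{ij}))_{i,j}$. The state is *central* if all these matrices are scalar.

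**2.2.1.** We will use the following standard facts (cf. [19, 12, 26]).

1. The convolution $*$-algebra $\mathcal D$ of $\mathbb D$ contains $\widehat{\mathcal O}$, and $\mathcal O$ acts on it by multipliers. The product map $\mathcal O\odot\widehat{\mathcal O}\to\mathcal D$ is bijective. For $x\in\widehat{\mathcal O}$ and $a\in\mathcal O$, the commutation relation writes $xa$ as a sum of terms $a_{(2)}x'$, where $a_{(2)}$ is the middle leg of the iterated coproduct. Hence $\mathcal D_\alpha:=\mathcal O_\alpha\widehat{\mathcal O}=\widehat{\mathcal O}\mathcal O_\alpha$.
2. Unitary representations of $\mathbb D$ are non-degenerate $*$-representations of $\mathcal D$. Each consists of a representation of $\Gamma$ and a compatible representation of $\mathbb G$, and its corepresentation unitary is the product of the two corresponding unitaries. Tensor products are formed separately for $\Gamma$ and for $\mathbb G$. The order of the factors for $\mathbb G$ depends on conventions and plays no role here.
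3. Let $E:\mathcal D\to\widehat{\mathcal O}$ be given by $E(ax)=h(a)x$. The regular representation of $\mathbb D$ is the G.N.S. representation of $\hat h\circ E$, where $\hat h$ is a Haar functional on $\widehat{\mathcal O}$.
4. The G.N.S. representation of a central state extends to a representation of $\mathbb D$ in which the cyclic vector is fixed by $\mathbb G$ [12].

**2.2.2. Convention.** — We treat two cases at once:
$$\text{(I)}\quad\mathbb H=\Gamma;\qquad\qquad\text{(II)}\quad\mathbb H=\mathbb D.$$
In both cases, a representation of $\mathbb H$ is written $(\mathscr H,\pi)$. It is *tempered* if it is weakly contained in the regular representation. It is *graded* if $\mathscr H$ carries a grading commuting with $\mathbb H$.

In case (II), an operator between representations is *admissible* if it intertwines the actions of $\mathbb G$. An unbounded self-adjoint operator is admissible if its resolvent is, and a vector is admissible if it is fixed by $\mathbb G$. In case (I), all operators and vectors are admissible. Admissibility is preserved by sums, products, adjoints, tensor products and functional calculus.

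### 2.3. Haagerup property

**2.3.1. Definition** (cf. 6.2 [9]). — A state $\mu$ of $S_u$ *vanishes at infinity* if $\|\mu(u^\alpha)\|\to0$ as $\alpha$ leaves the finite subsets of $I$. We say that $\Gamma$ has the *Haagerup property* if $\varepsilon$ is a pointwise limit of states vanishing at infinity. If these states can be chosen central, we speak of the *central Haagerup property*.

**2.3.2. Remark.** — By 6.4 [10], $\Gamma$ has the central Haagerup property if, and only if, $\mathbb D$ has the Haagerup property in the sense of [9]. This property depends only on the C\*-tensor category of representations of $\mathbb G$ ([20], see also [15, 12]).

**2.3.3. Lemma.** — *Assume that $\mathbb H$ has the Haagerup property. Let $Y\subset\mathcal O$ be finite and $\delta>0$. There exist a representation $(\mathscr H,\pi)$ of $\mathbb H$ and an admissible unit vector $\xi$ such that the state $\langle\xi,\pi(\cdot)\xi\rangle$ vanishes at infinity and*
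$$\|\pi(a)\xi-\varepsilon(a)\xi\|\leqslant\delta\quad\text{for all }a\in Y\cup Y^*.\tag{2.2}$$

*Proof.* Take the G.N.S. construction of a state $\mu$ as in 2.3.1, using 2.3.2 and 2.2.1 (4) in case (II). The square of the left-hand side is $\mu\big((a-\varepsilon(a))^*(a-\varepsilon(a))\big)$, which tends to $0$ as $\mu\to\varepsilon$. ∎

## 3. Equivariant Kasparov theory

### 3.1. K-amenability

**3.1.1. Definition.** — Let $(\mathscr H,\pi)$ be a representation of $\mathbb H$. A *cycle* on $\mathscr H$ is a bounded admissible operator $F$ such that $F^*F-1$, $FF^*-1$ and $[F,\pi(a)]$, for $a\in\mathcal O$, are compact. A *homotopy* is a bounded $*$-strongly continuous family $(F_r)_{r\in[0,1]}$ of cycles for which these compact operators are norm continuous in $r$.

A cycle defines an equivariant Kasparov bimodule $\big(\mathscr H\oplus\mathscr H,\big(\begin{smallmatrix}0&F^*\\F&0\end{smallmatrix}\big)\big)$ in the sense of [3]. Indeed, the equivariance condition can be tested on each block of $c_0(\Gamma)$. There it amounts to the compactness of the $[F,\pi(u^\alpha_{ij})]$, since in case (II) the operator $F$ commutes with $\mathbb G$.

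In the same way, a homotopy defines a Kasparov bimodule over $C([0,1])$. Thus the class $[F]\in KK_{\mathbb H}(\mathbb C,\mathbb C)$ is a homotopy invariant. A unitary commuting with $\mathbb H$ is a degenerate cycle, and its class is zero.

**3.1.2. Definition** ([22]). — The quantum group $\mathbb H$ is *K-amenable* if the unit of $KK_{\mathbb H}(\mathbb C,\mathbb C)$ is represented by a Kasparov bimodule whose underlying representation is tempered.

**3.1.3. Theorem** (cf. 1.4 [22]). — *If $\mathbb H$ is K-amenable, then for every separable $\mathbb H$-C\*-algebra $A$ the canonical map from the full crossed product of $A$ to the reduced one is a KK-equivalence. The K-amenability of $\Gamma$ is equivalent to the existence of $\kappa\in KK(S,\mathbb C)$ such that $\lambda^*(\kappa)=[\varepsilon]$ in $KK(S_u,\mathbb C)$.*

### 3.2. Asymptotically invariant projections

The next criterion is a variant of the familiar description of K-homology by asymptotically commuting projections (cf. [8]). We give a direct proof.

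**3.2.1. Definition.** — Let $(\mathscr H,\pi)$ be a graded representation of $\mathbb H$, and put $p_-=(1-\gamma)/2$. An *asymptotic homotopy* on $\mathscr H$ is a norm continuous family $(x_{t,r})$ of admissible compact operators, indexed by $[1,\infty)\times[0,1]$, such that:

1. $p_-+x_{t,r}$ is a self-adjoint projection for all $t,r$;
2. $\sup_r\|[x_{t,r},\pi(a)]\|\to0$ as $t\to\infty$, for all $a\in\mathcal O$.

**3.2.2. Proposition.** — *Let $(x_{t,r})$ be an asymptotic homotopy on $\mathscr H$. Let $\Omega\in\mathscr H$ be an even unit vector fixed by $\mathbb H$, and $\mathscr H_1\subset\mathscr H$ a tempered graded subrepresentation. Assume that, for all $t$, we have $x_{t,0}=\theta_\Omega$ and $x_{t,1}$ vanishes on $\mathscr H_1^\perp$. Then $\mathbb H$ is K-amenable.*

*Proof.* By uniform continuity on compact sets, there is a sequence $1=t_0<t_1<\cdots$ tending to infinity such that $\sup_r\|x_{t_{n+1},r}-x_{t_n,r}\|\to0$. On the representation $\ell^2(\mathbb Z)\otimes\mathscr H$, let $\tau$ be the shift which lowers the index by one, and consider the projections
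$$Q_r=\bigoplus_{n<0}p_-\ \oplus\ \bigoplus_{n\geqslant0}(p_-+x_{t_n,r}).$$
They are admissible and depend strongly continuously on $r$.

The operators $[Q_r,1\otimes\pi(a)]$ and $\tau^*Q_r\tau-Q_r$ are block diagonal. Their blocks are compact, norm continuous in $r$, and tend to $0$ uniformly in $r$. Hence these operators are compact and norm continuous in $r$. It follows that
$$F_r=Q_r\tau Q_r+1-Q_r$$
is a homotopy of cycles.

On $\ell^2(\mathbb Z)\otimes\Omega^\perp$, the operator $F_0$ is the unitary $\tau p_-+1-p_-$, which commutes with $\mathbb H$. On the trivial representation $\ell^2(\mathbb Z)\otimes\Omega$, it is a coisometry with one-dimensional kernel. Therefore $[F_0]=1$. Similarly, $F_1$ is degenerate on $\ell^2(\mathbb Z)\otimes\mathscr H_1^\perp$. Hence $1=[F_1]$ is represented on the tempered representation $\ell^2(\mathbb Z)\otimes\mathscr H_1$. ∎

## 4. Tensor products of spectral triples

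### 4.1. The additivity formula

**4.1.1. Definition.** — A *triple* $(\mathscr H,\pi,D)$ consists of a graded representation of $\mathbb H$ and an odd admissible self-adjoint operator with compact resolvent. The *product* of two triples is
$$\big(\mathscr H_1\otimes\mathscr H_2,\ (\pi_1\otimes\pi_2)\Delta,\ D_1\otimes1+\gamma_1\otimes D_2\big),$$
graded by $\gamma_1\otimes\gamma_2$. Let $\alpha\in I$. If all the commutators $[D,\pi(u^\alpha_{il})]$ of a triple are bounded, we set
$$T_\alpha(D)=\sum_{i,l}q^\alpha_i\,[D,\pi(u^\alpha_{il})]\,[D,\pi(u^\alpha_{il})]^*.$$

The operator $D=D_1\otimes1+\gamma_1\otimes D_2$ preserves the tensor products of eigenspaces of $D_1^2$ and $D_2^2$, which are finite-dimensional. Hence it is essentially self-adjoint on the algebraic tensor product of the domains, and $D^2=D_1^2\otimes1+1\otimes D_2^2$. So the product is again a triple. This operation is associative.

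**4.1.2. Proposition.** — *If $T_\alpha(D_1)$ and $T_\alpha(D_2)$ are defined, then so is $T_\alpha(D)$ for the product triple, and*
$$T_\alpha(D)=T_\alpha(D_1)\otimes1+1\otimes T_\alpha(D_2).$$

*Proof.* Put $a_{ij}=\pi_1(u^\alpha_{ij})$, $b_{ij}=\pi_2(u^\alpha_{ij})$, $A_{ij}=[D_1,a_{ij}]$ and $B_{ij}=[D_2,b_{ij}]$. On the algebraic tensor product of the domains, we have
$$[D,\pi(u^\alpha_{il})]=\sum_j\big(A_{ij}\otimes b_{jl}+\gamma_1a_{ij}\otimes B_{jl}\big).$$
Hence this commutator is bounded. Apply the derivations $[D_1,\cdot\,]$ and $[D_2,\cdot\,]$ to the last two relations of (2.1). By (1.1), we obtain
$$G_{jk}:=\sum_iq_iA_{ij}a_{ik}^*=\sum_iq_ia_{ij}A_{ik}^*,\qquad H_{jk}:=\sum_lB_{jl}b_{kl}^*=\sum_lb_{jl}B_{kl}^*.$$
Expanding the definition of $T_\alpha(D)$ now gives
$$
\begin{aligned}
T_\alpha(D)={}&\sum_{j,k}\Big(\sum_iq_iA_{ij}A_{ik}^*\Big)\otimes\Big(\sum_lb_{jl}b_{kl}^*\Big)\\
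&+\sum_{j,k}\gamma_1\Big(\sum_iq_ia_{ij}a_{ik}^*\Big)\gamma_1\otimes\Big(\sum_lB_{jl}B_{kl}^*\Big)\\
&+\sum_{j,k}(G_{jk}\gamma_1+\gamma_1G_{jk})\otimes H_{jk}.
\end{aligned}
$$
By (2.1), the first line equals $T_\alpha(D_1)\otimes1$ and the second equals $1\otimes T_\alpha(D_2)$. The third vanishes, since $G_{jk}$ is odd. ∎

**4.1.3. Corollary.** — *For each $\alpha\in I$, there is a constant $C_\alpha$ with the following property. Let $(\mathscr H_m,\pi_m,D_m)$, $1\leqslant m\leqslant n$, be triples such that $\|[D_m,\pi_m(u^\alpha_{ij})]\|\leqslant c_m$ for all $i,j$. Then their product satisfies*
$$\|[D,\pi(u^\alpha_{ij})]\|\leqslant C_\alpha\,(c_1^2+\dots+c_n^2)^{1/2}\quad\text{for all }i,j.$$

*Proof.* By 4.1.2 and induction,
$$q_i\|[D,\pi(u^\alpha_{ij})]\|^2\leqslant\|T_\alpha(D)\|\leqslant\sum_m\|T_\alpha(D_m)\|\leqslant d_\alpha\Big(\sum_lq_l\Big)\sum_mc_m^2.\qquad∎$$

### 4.2. Triples associated with an almost invariant vector

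**4.2.1. Proposition.** — *Let $(\mathscr H,\pi)$ be a representation of $\mathbb H$, and let $\xi$ be an admissible unit vector satisfying (2.2) for a finite set $Y$ and some $\delta>0$. Consider*
$$\mathscr K=\mathbb Ce\oplus\mathscr H\oplus\mathscr H,\qquad\rho=\varepsilon\oplus\pi\oplus\pi,$$
*where $e$ is a unit vector fixed by $\mathbb H$, the first two summands are even and the last is odd. Let $\xi^+$ be the even copy of $\xi$. There exist triples $(\mathscr K,\rho,D(s))$, $0<s\leqslant1$, with the following properties, where $D(0)$ denotes the zero operator in $\mathbb Ce$:*

1. *$\|[D(s),\rho(a)]\|\leqslant5\delta$ for all $a\in Y$ and $0<s\leqslant1$;*
2. *$s\mapsto f(D(s))$ is norm continuous on $[0,1]$, for all $f\in C_0(\mathbb R)$;*
3. *$D(1)\xi^+=0$ and $D(1)^2\geqslant1-\theta_{\xi^+}$.*

*Proof.* Lemma 8.1 provides an admissible self-adjoint operator $L\geqslant0$ in $\mathscr H$ with compact resolvent, such that $L\xi=0$ and $\|[L,\pi(a)]\|\leqslant\delta$ for $a\in Y$. For $c\geqslant1$, put
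$$B_c=0\oplus\begin{pmatrix}0&L+c\\L+c&0\end{pmatrix}.$$
Then $B_ce=0$, $B_c^2\geqslant c^2(1-\theta_e)$, and $\|[B_c,\rho(a)]\|\leqslant\delta$ for $a\in Y$.

Let $(O_s)_{1/2\leqslant s\leqslant1}$ be a continuous path of rotations of the plane spanned by $e$ and $\xi^+$, extended by the identity, such that $O_{1/2}=1$ and $O_1e=\xi^+$. These unitaries are even and admissible. We set
$$D(s)=B_{1/(2s)}\quad\text{for }0<s\leqslant\tfrac12,\qquad D(s)=O_sB_1O_s^*\quad\text{for }\tfrac12\leqslant s\leqslant1.$$
Statement 3 is clear, and so is statement 2 on $(0,1]$. Continuity at $0$ follows from $\|f(B_c)-f(0)\theta_e\|\leqslant\sup_{|x|\geqslant c}|f(x)|$.

It remains to prove statement 1 for $s\geqslant1/2$. Let $p$ be the projection onto the span of $e$ and the two copies of $\xi$. It commutes with $B_1$ and $O_s$, we have $\|B_1p\|=1$, and $O_s=1$ on the range of $1-p$. Hence $y=D(s)-B_1$ satisfies $y=pyp$ and $\|y\|\leqslant2$. For $a\in Y$, the operators $(\rho(a)-\varepsilon(a))p$ and $p(\rho(a)-\varepsilon(a))$ have norm at most $\delta$ by (2.2). Therefore $\|[y,\rho(a)]\|\leqslant4\delta$. ∎

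### 4.3. Case of a tensor power

**4.3.1. Lemma.** — *Let $(\mathscr K,\rho)$ be a representation of $\Gamma$, $\xi\in\mathscr K$ a unit vector and $\mu=\langle\xi,\rho(\cdot)\xi\rangle$. Let $\Pi$ be the tensor product representation on $\mathscr H'\otimes\mathscr K^{\otimes n}\otimes\mathscr H''$, where $\mathscr H'$ and $\mathscr H''$ are arbitrary representations. Let $N=\sum_{m=1}^n(1-\theta_\xi)_m$, where the $m$-th term acts on the $m$-th copy of $\mathscr K$. Let $P$ be the spectral projection of $N$ for $[0,n/4]$. If $\|\mu(u^\alpha)\|\leqslant1/16$, then*
$$\|P\,\Pi(u^\alpha_{ij})\,P\|\leqslant2^{-n}\quad\text{for all }i,j.$$

*Proof.* The matrix $(\Pi(u^\alpha_{ij}))$ is a product $U'U_1\cdots U_nU''$ of unitary matrices, one for each tensor factor. Since $P$ commutes with $U'$ and $U''$, it suffices to bound $PU_1\cdots U_nP$.

For $A\subset\{1,\dots,n\}$, let $p^A_m$ be $(1-\theta_\xi)_m$ if $m\in A$, and $(\theta_\xi)_m$ otherwise. Put $P_A=p_1^A\cdots p_n^A$. Then $P$ is the orthogonal sum of the $P_A$ with $|A|\leqslant n/4$. For two such sets $A$ and $B$, we have
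$$P_AU_1\cdots U_nP_B=(p_1^AU_1p_1^B)\cdots(p_n^AU_np_n^B).$$
Every factor is a contraction. The factors with $m\notin A\cup B$ have norm $\|\mu(u^\alpha)\|$, and there are at least $n/2$ of them. So the product has norm at most $4^{-n}$. An operator matrix of size at most $2^n$ with such entries has norm at most $2^{-n}$. ∎

## 5. Approximate embeddings in the regular representation

### 5.1. Truncation of coefficients

**5.1.1. Proposition-Definition.** — *Let $(\mathscr H,\pi)$ be a graded representation of $\mathbb H$. Put $\mathscr R(\mathscr H)=L^2(\mathbb G)\otimes\mathscr H$, graded by $1\otimes\gamma$, and $\tilde\lambda=\lambda\otimes1$. Then $\tilde\lambda$ underlies a graded representation of $\mathbb H$ contained in a multiple of the regular one, for which the isometry $V:v\mapsto\Lambda(1)\otimes v$ is admissible.*

*Proof.* There is nothing to prove in case (I). In case (II), we induce from $\mathbb G$ to $\mathbb D$. Let $\mathscr H_0=\pi(\widehat{\mathcal O})\mathscr H$. By 2.2.1 (1), the left $\mathcal D$-module $\mathcal D\odot_{\widehat{\mathcal O}}\mathscr H_0$ is identified with $\mathcal O\odot\mathscr H_0$. Under this identification, the inner product of $\mathscr R(\mathscr H)$ reads
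$$\langle d\otimes v,d'\otimes v'\rangle=\langle v,\pi(E(d^*d'))v'\rangle.$$
Thus $\mathcal D$ acts by a non-degenerate $*$-representation. It acts by bounded operators, since $\mathcal O$ acts by $\tilde\lambda$ and $\widehat{\mathcal O}$ is a union of finite-dimensional C\*-algebras. By construction, $V$ is $\widehat{\mathcal O}$-linear.

As a representation of $\mathbb G$, the space $\mathscr H$ is a direct sum of minimal left ideals $\widehat{\mathcal O}p$, with inner product $\hat h(x^*y)$. The corresponding summand of $\mathscr R(\mathscr H)$ is the completion of $\mathcal Dp$ for the inner product $\hat h(E(d^*d'))$. By 2.2.1 (3), it is contained in the regular representation. ∎

Given an even admissible projection $P$ on $\mathscr H$, we consider the unital completely positive map
$$\omega(a)=P\pi(a)P+h(a)(1-P),\qquad a\in S_u.\tag{5.1}$$

**5.1.2. Lemma.** — *Let $J\subset I$ be a finite symmetric set. There is an even admissible self-adjoint operator $X$ on $\mathscr R(\mathscr H)$, commuting with $\tilde\lambda(\mathcal O)$, such that*
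$$\langle\Lambda(a)\otimes v,X(\Lambda(b)\otimes w)\rangle=\langle v,\omega(E_J(a^*b))w\rangle\tag{5.2}$$
*for all $a,b\in\mathcal O$ and $v,w\in\mathscr H$. It maps $\Lambda(b)\otimes\mathscr H$ into $\Lambda(b\mathcal O_J)\otimes\mathscr H$. Moreover, $\|X\|\leqslant M_J$, where $M_J$ does not depend on $(\mathscr H,\pi,P)$.*

*Proof.* Let $(z_m)$ be an orthonormal basis of $\mathcal O_J$. We have $E_J(a)=E_J(a^*)^*=\sum_mh(az_m)z_m^*$. Hence
$$X=\sum_mR(z_m)\otimes\omega(z_m^*)$$
satisfies (5.2), and we can take $M_J=\sum_m\|R(z_m)\|\,\|z_m\|$. The form (5.2) is Hermitian, so $X$ is self-adjoint. Only admissibility in case (II) remains to be checked.

Denote also by $E_J$ the projection of $\mathcal D=\bigoplus_\alpha\mathcal D_\alpha$ onto $\bigoplus_{\alpha\in J}\mathcal D_\alpha$. For $d\in\mathcal D$, put $\omega(d)=P\pi(d)P+\pi(E(d))(1-P)$. Both maps are $\widehat{\mathcal O}$-bimodule maps, by 2.2.1 (1) and the admissibility of $P$. Therefore, on $\mathcal D\odot_{\widehat{\mathcal O}}\mathscr H_0$, formula (5.2) reads
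$$\langle d\otimes v,X(d'\otimes v')\rangle=\langle v,\omega(E_J(d^*d'))v'\rangle.$$
It follows that $\langle c\zeta,X\zeta'\rangle=\langle\zeta,Xc^*\zeta'\rangle$ for $c\in\mathcal D$ and $\zeta,\zeta'$ in this dense subspace. Hence $X$ commutes with $\mathcal D$. ∎

### 5.2. Construction of the embeddings

The operator $X$ need not be positive. We show that its negative part is small on the range of $V$ when the coefficients removed by $E_J$ are small.

**5.2.1. Proposition.** — *Let $J\subset I$ be a finite symmetric set and $\delta>0$. There exists $\eta=\eta(J,\delta)>0$ with the following property. Let $(\mathscr H,\pi)$ be any graded representation of $\mathbb H$ and $P$ an even admissible projection such that*
$$\|P\pi(u^\alpha_{ij})P\|\leqslant\eta\quad\text{for all }\alpha\notin J\text{ and all }i,j.$$
*Then there is an even admissible isometry $W:\mathscr H\to\mathscr R(\mathscr H)$ such that*
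$$\big\|P\big(W^*\tilde\lambda(u^\alpha_{ij})W-\pi(u^\alpha_{ij})\big)P\big\|\leqslant\delta\quad\text{for all }\alpha\in I\text{ and all }i,j.$$

*Proof.* Put $\delta'=\delta/5$, and write $x_\pm=\max(\pm x,0)$. There is a real polynomial $\varphi$ such that
$$x_-\leqslant\delta'-x\varphi(x)^2\quad\text{for }|x|\leqslant M_J.\tag{5.3}$$
Indeed, a continuous function with values in $[0,1]$, equal to $1$ for $x\leqslant0$ and to $0$ for $x\geqslant\delta'/2$, satisfies (5.3) with $\delta'/2$ in place of $\delta'$. It suffices to approximate this function uniformly.

Let $c$ be the maximum of $|\varphi|$ on $[-M_J,M_J]$. Let $(y_l)$ be an orthonormal basis of the finite-dimensional space spanned by $1$ and the products of at most $\deg\varphi$ elements of $\mathcal O_J$. Let $c'$ be the sum of the absolute values of the coordinates of all the $y_l^*y_m$ in the basis $(u^\alpha_{ij})$. We choose $\eta>0$ such that
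$$\eta\leqslant\delta'\quad\text{and}\quad c^2c'\eta\leqslant\delta'.$$
This choice depends only on $J$ and $\delta$.

Let $(\mathscr H,\pi,P)$ be as in the statement, with $\omega$ and $X$ as in §5.1. Since $h$ vanishes on $\mathcal O_\alpha$ for $\alpha\notin J$, we have
$$\|\omega(u^\alpha_{ij})-\omega(E_Ju^\alpha_{ij})\|\leqslant\eta\quad\text{for all }\alpha,i,j.\tag{5.4}$$
Let $v\in\mathscr H$ be a unit vector and $\zeta=\varphi(X)Vv$. By 5.1.2, we can write $\zeta=\sum_l\Lambda(y_l)\otimes v_l$, with $\|v_l\|\leqslant\|\zeta\|\leqslant c$. By (5.2), (5.4) and the complete positivity of $\omega$,
$$\langle\zeta,X\zeta\rangle\geqslant\sum_{l,m}\langle v_l,\omega(y_l^*y_m)v_m\rangle-c^2c'\eta\geqslant-\delta'.$$
Then (5.3) gives $\langle Vv,X_-Vv\rangle\leqslant2\delta'$. Thus the positive operator $b=V^*X_-V$ has norm at most $2\delta'$.

Since $V^*XV=\omega(1)=1$, we have $V^*X_+V=1+b$. Hence
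$$W=X_+^{1/2}V(1+b)^{-1/2}$$
is an even admissible isometry. Let $a=u^\alpha_{ij}$, so that $\|a\|\leqslant1$. Since $X$ commutes with $\tilde\lambda(a)$, formula (5.2) gives
$$(1+b)^{1/2}\,W^*\tilde\lambda(a)W\,(1+b)^{1/2}=\omega(E_Ja)+V^*X_-^{1/2}\tilde\lambda(a)X_-^{1/2}V.$$
The right-hand side lies within $\eta+\|b\|$ of $\omega(a)$. Moreover, $\|1-(1+b)^{-1/2}\|\leqslant\|b\|/2$. Therefore
$$\|W^*\tilde\lambda(a)W-\omega(a)\|\leqslant\eta+2\|b\|\leqslant\delta.$$
We conclude by noting that $P\omega(a)P=P\pi(a)P$. ∎

**5.2.2. Lemma.** — *Let $W:\mathscr H\to\mathscr R(\mathscr H)$ be an isometry, and put $\Theta(a)=W^*\tilde\lambda(a)W-\pi(a)$. Let $x$ be a contraction on $\mathscr H$ such that $Px=x$. For all $a\in\mathcal O$, we have*
$$\|(\tilde\lambda(a)W-W\pi(a))x\|^2\leqslant\|P\Theta(a^*a)P\|+2\|a\|\,\|P\Theta(a)P\|+4\|a\|\,\|[\pi(a),x]\|.$$

*Proof.* Let $y=(\tilde\lambda(a)W-W\pi(a))x$. Expanding, we find $y^*y=x^*\Theta(a^*a)x-z-z^*$, where
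$$z=x^*\Theta(a)^*\pi(a)x=x^*\Theta(a)^*x\,\pi(a)+x^*\Theta(a)^*[\pi(a),x].$$
It remains to use $x=Px$ and $\|\Theta(a)\|\leqslant2\|a\|$. ∎

## 6. Haagerup property and K-amenability

### 6.1. An infinite tensor product

In this paragraph, we assume that $\mathbb H$ has the Haagerup property.

**6.1.1. Notations.** — Let $I_1\subset I_2\subset\cdots$ be finite sets with union $I$. For each $k\geqslant1$, we make the following choices, in this order.

- We apply 2.3.3 and 4.2.1 with $Y=\{u^\alpha_{ij}\,;\,\alpha\in I_k\}$ and $\delta=1/(5k)$. We obtain $(\mathscr K_k,\rho_k)$, vectors $e_k$ and $\xi_k^+$, and operators $D_k(s)$. The state $\mu_k=\langle\xi_k^+,\rho_k(\cdot)\xi_k^+\rangle$ vanishes at infinity.
- We choose a finite symmetric set $J_k$ such that $\|\mu_k(u^\alpha)\|\leqslant1/16$ for $\alpha\notin J_k$.
- We choose an integer $n_k\geqslant1$ such that $2^{-n_k}\leqslant\eta(J_k,1/k)$. Here it is essential that the constant of 5.2.1 does not depend on the representation.

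Let $(\mathscr F,\Pi)$ be the inductive limit of the graded representations $\mathscr K_1^{\otimes n_1}\otimes\cdots\otimes\mathscr K_k^{\otimes n_k}$ along the isometries $v\mapsto v\otimes e_{k+1}^{\otimes n_{k+1}}$. These isometries are even and equivariant, because the $e_k$ are even and fixed by $\mathbb H$. The vector $\Omega=\bigotimes_ke_k^{\otimes n_k}$ is also even and fixed by $\mathbb H$.

Let $N_k$ and $P_k$ be the operators on $\mathscr F$ defined in 4.3.1 for the factor $\mathscr K_k^{\otimes n_k}$ and the vector $\xi_k^+$. The projection $P_k$ is even and admissible. By 4.3.1 and 5.2.1, there is an even admissible isometry $W_k:\mathscr F\to\mathscr R(\mathscr F)$ satisfying the conclusion of 5.2.1 for $P_k$, with $\delta=1/k$. By linearity,
$$\lim_{k\to\infty}\big\|P_k\big(W_k^*\tilde\lambda(a)W_k-\Pi(a)\big)P_k\big\|=0\quad\text{for all }a\in\mathcal O.\tag{6.1}$$

Let $\mathbf s=(s_k)_{k\geqslant1}$ be a finitely supported sequence in $[0,1]$. We identify $\mathscr F(\mathbf s)=\bigotimes_{s_k>0}\mathscr K_k^{\otimes n_k}$ with a subrepresentation of $\mathscr F$, by inserting the vectors $e_k$ in the missing factors. Let $D(\mathbf s)$ be the operator in $\mathscr F(\mathbf s)$ given by the product of the triples
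$$\big(\mathscr K_k,\ \rho_k,\ n_k^{-1/2}D_k(s_k)\big),\qquad s_k>0,$$
each repeated $n_k$ times. For $\mathbf s=0$, it is the zero operator in $\mathbb C\Omega$.

**6.1.2. Lemma.** — *We have the following statements.*

1. *For $f\in C_0(\mathbb R)$, the operator $f(D(\mathbf s))$ is compact and admissible. For each $l$, it depends norm continuously on $\mathbf s\in[0,1]^l\times\{0\}$.*
2. *If $\alpha\in I_k$ whenever $s_k>0$, then on $\mathscr F(\mathbf s)$ we have*
$$\|[D(\mathbf s),\Pi(u^\alpha_{ij})]\|\leqslant C_\alpha\Big(\sum_{s_k>0}k^{-2}\Big)^{1/2}.$$
3. *If $s_k=1$ and $f$ vanishes outside $[-\frac12,\frac12]$, then $P_kf(D(\mathbf s))=f(D(\mathbf s))$.*

*Proof.* 1. Only continuity needs a proof. The functions $f_0(x)=e^{-x^2}$ and $f_1(x)=xe^{-x^2}$ generate $C_0(\mathbb R)$, so it suffices to consider them. List as $D'_1,\dots,D'_n$ the operators $n_k^{-1/2}D_k(s_k)$ for $k\leqslant l$, with their repetitions. On the tensor product of the corresponding factors, we have
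$$f_0(D(\mathbf s))=\bigotimes_mf_0(D'_m),\qquad f_1(D(\mathbf s))=\sum_m\Big(\bigotimes_{j<m}\gamma f_0(D'_j)\Big)\otimes f_1(D'_m)\otimes\Big(\bigotimes_{j>m}f_0(D'_j)\Big).$$
These formulas also hold when some $s_k$ vanish, since $f(D_k(0))=f(0)\theta_{e_k}$. Continuity then follows from 4.2.1 (2).

2\. Apply 4.1.3. By 4.2.1 (1), each $k$ with $s_k>0$ contributes $n_k$ terms $c_m=n_k^{-1/2}k^{-1}$.

3\. The operator $D(\mathbf s)^2$ is a sum of positive operators acting on distinct tensor factors. By 4.2.1 (3), $\theta_{\xi_k^+}$ is the kernel projection of $D_k(1)$, and $D_k(1)^2\geqslant1-\theta_{\xi_k^+}$. Hence, on $\mathscr F(\mathbf s)$, the operator $N_k$ commutes with $D(\mathbf s)^2$ and $N_k\leqslant n_kD(\mathbf s)^2$. So the spectral subspace of $D(\mathbf s)^2$ for $[0,\frac14]$ lies in the range of $P_k$. ∎

### 6.2. The main theorem

**6.2.1. Theorem.** — *Let $\Gamma$ be a countable discrete quantum group and $\mathbb D$ its Drinfeld double.*

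1. *If $\Gamma$ has the Haagerup property, then $\Gamma$ is K-amenable.*
2. *If $\mathbb D$ has the Haagerup property, that is, if $\Gamma$ has the central Haagerup property, then $\mathbb D$ is K-amenable.*

*Proof.* We use the notations of §6.1 and construct an asymptotic homotopy as in 3.2.2. For $t\geqslant1$ and $k\geqslant1$, put
$$\chi_k(t)=\max(0,1-|t-k|),\qquad\sigma_k(t)=\min\big(1,\max(0,2-|t-k|)\big).$$
We have $\sum_k\chi_k(t)=1$, and $\sigma_k(t)=1$ whenever $\chi_k(t)>0$. The sequence $\sigma(t)=(\sigma_k(t))_k$ has at most four nonzero terms, all of index $k>t-2$.

*First step: a homotopy on $\mathscr F$.* Fix a continuous function $w$ from $\mathbb R$ to the unit circle such that $w(0)=1$, $w(-x)=\overline{w(x)}$, and $w(x)=-1$ for $|x|\geqslant\frac12$. Let $g=(1+w)/2\in C_0(\mathbb R)$, and put
$$x_{t,r}=\gamma\,g\big(D(r\sigma(t))\big),\qquad t\geqslant1,\ r\in[0,1].$$
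By 6.1.2 (1), this is a norm continuous family of admissible compact contractions. We have $x_{t,0}=\theta_\Omega$.

If $D$ is odd, then $\gamma w(D)\gamma=w(D)^*$, so $\gamma w(D)$ is a self-adjoint unitary. The operator $p_-+x_{t,r}$ equals $\frac12\big(1+\gamma w(D(r\sigma(t)))\big)$ on $\mathscr F(r\sigma(t))$, and equals $p_-$ on the orthogonal complement. Hence it is a self-adjoint projection.

Fix $a\in\mathcal O$. By 6.1.2 (2), the norm of $[D(r\sigma(t)),\Pi(a)]$ is $O(1/t)$ for large $t$, uniformly in $r$. The functions $f\in C_0(\mathbb R)$ such that
$$\sup_r\|[f(D(r\sigma(t))),\Pi(a)]\|\to0\quad\text{as }t\to\infty$$
form a closed subalgebra. It contains $(x\pm i)^{-1}$ by (1.1), so it contains $g$. Thus $(x_{t,r})$ is an asymptotic homotopy. We write $x_t=x_{t,1}$.

*Second step: transport to the regular representation.* Let $(\mathscr H_1,\pi_1)$ be the direct sum of copies of $(\mathscr R(\mathscr F),\tilde\lambda)$ indexed by $k\geqslant1$. It is tempered by 5.1.1. The formula
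$$Z_tv=\big(\chi_k(t)^{1/2}\,W_kv\big)_{k\geqslant1}$$
defines a norm continuous family of even admissible isometries $Z_t:\mathscr F\to\mathscr H_1$. For $a\in\mathcal O$, we have
$$\|(\pi_1(a)Z_t-Z_t\Pi(a))x_t\|^2\leqslant\sum_k\chi_k(t)\,\|(\tilde\lambda(a)W_k-W_k\Pi(a))x_t\|^2.$$
If $\chi_k(t)>0$, then $k>t-1$, and $P_kx_t=x_t$ by 6.1.2 (3). Hence Lemma 5.2.2, formula (6.1) and the first step give
$$\lim_{t\to\infty}\|(\pi_1(a)Z_t-Z_t\Pi(a))x_t\|=0.\tag{6.2}$$

Let $(\mathscr H,\pi)=(\mathscr F\oplus\mathscr H_1,\Pi\oplus\pi_1)$. Define even admissible isometries $Z_{t,r}:\mathscr F\to\mathscr H$ and compact operators $y_{t,r}$ by
$$Z_{t,r}v=\sqrt{1-r}\,v\oplus\sqrt r\,Z_tv,\qquad y_{t,r}=Z_{t,r}\,x_t\,Z_{t,r}^*.$$
Since $Z_{t,r}$ is an even isometry, the operator
$$p_-+y_{t,r}=p_-(1-Z_{t,r}Z_{t,r}^*)+Z_{t,r}(p_-+x_t)Z_{t,r}^*$$
is a self-adjoint projection. Up to errors which tend to $0$ in norm, uniformly in $r$, we have
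$$\pi(a)y_{t,r}\approx Z_{t,r}\Pi(a)x_tZ_{t,r}^*\approx Z_{t,r}x_t\Pi(a)Z_{t,r}^*\approx y_{t,r}\pi(a).$$
Here we used successively (6.2), the first step, and the adjoint of (6.2) for $a^*$. Thus $(y_{t,r})$ is an asymptotic homotopy on $\mathscr H$.

*Conclusion.* We have $y_{t,0}=x_{t,1}\oplus0$, and $y_{t,1}$ vanishes on $\mathscr H_1^\perp$. The concatenation in $r$ of $(x_{t,r}\oplus0)$ and $(y_{t,r})$ therefore satisfies the hypotheses of 3.2.2. Hence $\mathbb H$ is K-amenable. ∎

Together with 3.1.3, this gives the following result.

**6.2.2. Corollary.** — *If $\Gamma$ has the Haagerup property, then $\lambda:S_u\to S$ is a KK-equivalence. So is the canonical map $A\rtimes_{\rm full}\Gamma\to A\rtimes_{\rm red}\Gamma$, for every separable $\Gamma$-C\*-algebra $A$. If $\Gamma$ has the central Haagerup property, the same holds for crossed products by $\mathbb D$.*

**6.2.3. Remarks.** —

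1. The converse of 6.2.1 already fails for groups. The group $\mathbb Z^2\rtimes SL_2(\mathbb Z)$ is K-amenable by [17], but relative property (T) excludes the Haagerup property.
2. Proposition 4.1.2 uses the finite-dimensional blocks of $c_0(\Gamma)$ and their quantum traces. We do not know a substitute for an arbitrary locally compact quantum group.

## 7. Monoidal equivalence and K-amenability

### 7.1. Ergodic actions

Consider an ergodic action of $\mathbb G$ on a separable unital C\*-algebra. Let $\delta_B:\mathcal B\to\mathcal B\odot\mathcal O$ be its algebraic core, and let $\phi$ be the invariant state, given by $(\mathrm{id}\otimes h)\delta_B=\phi(\cdot)1$. Denote by $B_u$ the enveloping C\*-algebra of $\mathcal B$, and by $\lambda_B:B_u\to B$ the surjection onto its image in the G.N.S. representation of $\phi$.

**7.1.1. Proposition.** — *If $\Gamma$ has the Haagerup property, then $\lambda_B$ is a KK-equivalence. The same holds for left actions.*

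*Proof.* We follow the argument of Cuntz [7]. By 6.2.1 and 3.1.3, there is $\kappa\in KK(S,\mathbb C)$ with $\lambda^*(\kappa)=[\varepsilon]$. The map $\delta_B$ extends to $*$-homomorphisms
$$\delta_0:B_u\to B_u\otimes S_u,\qquad\delta_1:B\to B_u\otimes S,\qquad\delta_2:B\to B\otimes S_u.$$
For $\delta_0$, this is the universal property. For $\delta_1$, note that $\mathrm{id}\otimes h$ is faithful on $B_u\otimes S$, so $(\mathrm{id}\otimes\lambda)\delta_0$ kills every $b$ with $\phi(b^*b)=0$. Finally, $\delta_2$ is implemented by the unitary $b\otimes a\mapsto\delta_B(b)(1\otimes a)$ of the Hilbert $S_u$-module $L^2(B,\phi)\otimes S_u$.

Let $\beta=\delta_1^*(1_{B_u}\otimes\kappa)\in KK(B,B_u)$. We have $\delta_1\lambda_B=(\mathrm{id}\otimes\lambda)\delta_0$ and $(\lambda_B\otimes\mathrm{id})\delta_1=(\mathrm{id}\otimes\lambda)\delta_2$. Hence
$$[\lambda_B]\otimes_B\beta=[(\mathrm{id}\otimes\varepsilon)\delta_0]=1_{B_u},\qquad\beta\otimes_{B_u}[\lambda_B]=[(\mathrm{id}\otimes\varepsilon)\delta_2]=1_B.$$
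The proof for left actions is symmetric. ∎

### 7.2. Case of a colinking quantum groupoid

**7.2.1. Notations.** — Let $\mathbb G_1$ and $\mathbb G_2$ be monoidally equivalent second countable compact quantum groups, with duals $\Gamma_1$ and $\Gamma_2$. The weak Hopf C\*-algebra of their colinking measured quantum groupoid is a direct sum $\bigoplus_{i,j=1,2}S_{ij}$ (cf. [11] and §3.3 [6]). The summand $S_{ij}$ carries an ergodic left action of $\mathbb G_i$ and an ergodic right action of $\mathbb G_j$. These have the same algebraic core and the same faithful invariant state [4]. Let $S^u_{ij}$ be the enveloping C\*-algebra of this core.

**7.2.2. Theorem.** —

1. *If $\Gamma_1$ has the Haagerup property, then $S_{ij}^u\to S_{ij}$ is a KK-equivalence for $(i,j)\neq(2,2)$.*
2. *If $\Gamma_1$ has the central Haagerup property, then $\Gamma_1$, $\Gamma_2$ and their Drinfeld doubles are K-amenable. Moreover, $\bigoplus_{i,j}S^u_{ij}\to\bigoplus_{i,j}S_{ij}$ is a KK-equivalence.*

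*Proof.* Statement 1 follows from 7.1.1, since $\mathbb G_1$ acts ergodically on these three summands. Under the hypothesis of statement 2, $\Gamma_2$ also has the central Haagerup property by 2.3.2. We then apply 6.2.1 and 7.1.1 to both quantum groups. ∎

**7.2.3. Examples.** — The duals of the free orthogonal and free unitary quantum groups have the central Haagerup property [12]. We thus recover their K-amenability [24, 23] without the Baum–Connes conjecture, and we obtain that of their Drinfeld doubles.

## 8. Appendix

The operator below plays the role of the weights used in [16] to make the resolvent of the Bott–Dirac operator compact.

**8.1. Lemma.** — *Let $(\mathscr H,\pi)$ be a representation of $\mathbb H$, $\xi$ an admissible unit vector, $Y\subset\mathcal O$ a finite set and $\delta>0$. There is an admissible self-adjoint operator $L\geqslant0$ with compact resolvent, such that $L\xi=0$ and $\|[L,\pi(a)]\|\leqslant\delta$ for all $a\in Y$.*

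*Proof.* Write $\mathscr H=\bigoplus_{j\geqslant0}\mathscr H_j$, with finite-dimensional (possibly zero) summands and $\mathscr H_0=\mathbb C\xi$. In case (II), we take the $\mathscr H_j$ invariant under $\mathbb G$. The projections $p_j$ onto $\mathscr H_0\oplus\dots\oplus\mathscr H_j$ form an approximate unit of the compact operators.

The convex hull of an approximate unit contains a quasicentral one [1]. Hence, for each $m\geqslant1$, there is a finite convex combination $v_m$ of the $p_j$ with $j\geqslant m$ such that $\|[v_m,\pi(a)]\|\leqslant2^{-m}\delta$ for all $a\in Y$. Put
$$L=\sum_{m\geqslant1}(1-v_m).$$
On $\mathscr H_j$, the terms with $m\geqslant j$ vanish, so $L$ acts by a finite scalar $l_j\geqslant0$, and $l_0=0$. Each $v_m$ vanishes on $\mathscr H_j$ for large $j$, so $l_j\to\infty$. Thus $L$ defines an admissible self-adjoint operator with compact resolvent.

The partial sums $L_n$ are bounded and satisfy $\|[L_n,\pi(a)]\|\leqslant\delta$ for $a\in Y$. For $v$ in the domain of $L$, we get $\|L_n\pi(a)v\|\leqslant\|a\|\,\|Lv\|+\delta\|v\|$ for all $n$. By monotone convergence, $\pi(a)v$ lies in the domain of $L$. Letting $n\to\infty$ gives $\|[L,\pi(a)]v\|\leqslant\delta\|v\|$. ∎
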